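# Cutting-planes for convex integer optimization in single-exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a cutting-plane algorithm for integer programming over a convex body in $\mathbb R^n$ whose boundary lies on an algebraic hypersurface of degree $D\ge 2$. Its running time is $D^{O(n)}$ times a polynomial, and it rests on a Carathéodory-type theorem whose constants do not depend on the dimension. In particular, convex polynomial programs with $n$ integer variables, fixed degree and a fixed number of constraints can be solved in $2^{O(n)}$ time. So can the exact closest vector problem in $\ell_p^n$, for every fixed rational $1<p<\infty$. The best bound previously known to us for either problem is $(\log n)^{O(n)}$.

## 1 Introduction

Consider a problem $\min\{Q(x):x\in\mathcal F\}$, where $Q$ is convex and $\mathcal F$ consists of the mixed-integer points of a convex set. With $n$ integer variables, the best general algorithm takes $(\log 2n)^{O(n)}$ time, up to polynomial factors [28]. One case is known to be faster: a convex quadratic can be minimized over $\mathbb Z^n$ in $2^{O(n)}$ time [23]. In other words, one can decide in that time whether an ellipsoid contains an integer point. To our knowledge no such bound was known for an $\ell_4$ ball, or for an intersection of two ellipsoids.

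Single-exponential algorithms do exist for finding an integer point in a dilation of a convex body $K$ [11, 13]. To turn such points into a point of $K$ one can average them, since the mean of $\tau$ integer vectors that are congruent modulo $\tau$ is an integer vector. There are $\tau^n$ residue classes to try, so what matters is how few points need to be averaged.

This paper studies the following property. For an integer $\tau\ge2$, call a convex set $K$ **$\tau$-spanned** if every finite nonempty $Y\subseteq K$ has a convex combination $x$ of at most $\tau$ of its points with

$$x\in \tfrac1\tau\,y+\left(1-\tfrac1\tau\right)K\qquad\text{for all }y\in Y. \tag{1}$$

Thus every inequality valid for $K$ has slack at $x$ at least $1/\tau$ times its largest slack over $Y$. Our results are as follows; the computational model is described in Definition 1.1.

**Theorem I.** Let $K\subset\mathbb R^n$ be a $\tau$-spanned centered convex body. Given $\tau$ and $\epsilon>0$, a randomized algorithm running in time $\tau^{O(n)}\cdot\mathrm{poly}$ either returns an integer point within distance $\epsilon$ of $K$, or asserts that $K\cap\mathbb Z^n=\emptyset$.

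The tolerance enters only through $\log(1/\epsilon)$, so integer data lead to exact answers. Our main structural result is that for broad classes of sets $\tau$ does not depend on the dimension.

**Theorem II.** Let $K\subseteq\mathbb R^N$ be closed and convex, with nonempty interior.

- (a) If a nonzero polynomial of degree at most $D\ge1$ vanishes on the boundary of $K$, then $K$ is $10D^2$-spanned.
- (b) If $K$ has a $\nu$-self-concordant barrier, where $\nu$ is a positive integer, then $K$ is $42\nu^2$-spanned.
- (c) If $K$ is the unit ball of $\ell_p^N$ with $1<p<\infty$, then $K$ is $\tau_p$-spanned, where $\tau_p$ depends only on $p$.

Part (a) covers every full-dimensional closed convex set described by polynomials whose degrees sum to $D$. The polynomials need not be convex. Being $\tau$-spanned is preserved by projection, so continuous variables cost only a polynomial factor. Consider the problem

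$$\min\big\{Q(x):\ g_j(x)\le0\ (j\le k),\quad a_i^Tx\le b_i\ (i\le m),\quad \|x\|^2\le R^2,\quad x\in\mathbb Z^n\times\mathbb R^d\big\}, \tag{2}$$

where $Q$ and the $g_j$ are convex polynomials of degree at most $D\ge2$ and all data are integral.

**Theorem III.** Let $0<\epsilon<1$, and let $L$ be the encoding length of (2) and $\epsilon$, plus $n+d+D$. In randomized time $((k+2)D)^{O(n)}L^{O(m+1)}$ one can either assert that (2) is infeasible, or find $x\in\mathbb Z^n\times\mathbb R^d$ that violates no inequality by more than $\epsilon$ and has $Q(x)$ at most $\epsilon$ above the optimal value. If $d=0$, such an $x$ is an exact optimal solution.

For fixed $k$ and $D$ the time is $2^{O(n)}\mathrm{poly}(L)$, even with $m=O(n/\log L)$ linear inequalities. Our last result concerns the closest vector problem.

**Theorem IV.** Fix a rational $p>1$. Given $W\in\mathbb Z^{N\times n}$ of rank $n$ and $t\in\mathbb Z^N$, the problem $\min\{\|Wx-t\|_p:x\in\mathbb Z^n\}$ can be solved by a randomized algorithm

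- (i) to additive error $\epsilon$, in time $2^{O(n)}\cdot\mathrm{poly}$;
- (ii) exactly, in time $2^{O(n)}\cdot\mathrm{poly}$, if $p$ is an integer or $N=O(n)$.

Under the Exponential Time Hypothesis the exact problem has no $2^{o(n)}$ algorithm [6], so the order of the exponent is optimal. We do not obtain a $2^{O(n)}$ algorithm for general integer programming, or for $p=1$ or $p=\infty$. Example 2.2 shows why the method stops short of polyhedra with many facets.

### Motivation and background

Bienstock and Michalka [8] approach problems of the above form through the set $\{(x,q):q\ge Q(x),\ x\in\mathcal F\}$. They relax $\mathcal F$ to the complement of a single set and characterize the resulting valid inequalities. For positive-definite quadratic $Q$, they separate these in polynomial time when the excluded set is a polyhedron or an ellipsoid. For $\mathcal F$ itself, the strongest valid inequality $q\ge\beta^Tx+\beta_0$ with a given $\beta$ is found by minimizing $Q(x)-\beta^Tx$ over $\mathcal F$. Theorem III solves this problem without relaxing integrality.

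Lenstra [22] showed that integer programming is polynomial in fixed dimension. Kannan [18] obtained the bound $n^{O(n)}$, and Reis and Rothvoss [28] the bound quoted above. See [5] for a survey. Convex semialgebraic sets were treated in [21]. For quasiconvex polynomials, [16, 17] reached a dependence of $2^{O(n\log n)}D^{O(n)}$. Recent work [3] handles nonconvex objectives in fixed dimension, which is a different question.

The Euclidean closest vector problem can be solved in $2^{n+o(n)}$ time [2], by an algorithm that also exploits midpoints of vectors of equal parity. The Voronoi cell method of [23] does not carry over to other norms, because in $\ell_3$ the number of Voronoi-relevant vectors is not bounded in terms of $n$ [9]. For $\ell_p$, approximation within a factor $1+\epsilon$ was known in time $(2+1/\epsilon)^{O(n)}$ [10], and later in time $2^{O(n)}\epsilon^{-n/\min\{p,2\}}$ [25].

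The closest work to ours is by Dadush, Eisenbrand and Rothvoss [12]. Their *cut-or-average* algorithm finds an integer point of any convex body in $2^{O(n)}$ time, given its residues modulo $5(n+1)$. The outline of our algorithm is theirs: fix the residues, collect nearly feasible points, and either cut or average. Their modulus comes from a Carathéodory theorem for the body that remains after cutting.

We use the fact that the average only has to lie in the original set $K$, and Theorem II then removes the dimension from the modulus. Maurey's dimension-free Carathéodory theorem [27] would not suffice, because the point being approximated may be exponentially close to the boundary of $K$.

Three further ideas come from elsewhere. Guessing the magnitudes of linear slacks is from [14, 12]. The doubling argument in Lemma 4.1 resembles the construction of barycentric spanners [4]. The property of $|s|^p$ used in Section 4.3 is akin to one used for $\ell_p$ regression [1].

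### Organization

Section 2 develops spanned sets and the averaging step. Section 3 presents the algorithm and proves Theorem I. Theorem II is proved in Section 4, and Theorems III and IV in Section 5.

**Definition 1.1.** We write $\mathcal B$ for the Euclidean unit ball. A *centered convex body* is a compact convex set $K$, given by a weak membership oracle together with rational data $a_0,r,R$ such that $a_0+r\mathcal B\subseteq K\subseteq a_0+R\mathcal B$; see [15]. By "poly" we mean a polynomial in the encoding length of the input, including $\epsilon$.

Any point returned by our randomized algorithms is nearly feasible as stated. Assertions of infeasibility and optimality are wrong with probability at most $2^{-n}$, which can be reduced by repetition.

## 2 Spanned sets and averages

To handle linear constraints cheaply we use a relative version of (1).

**Definition 2.1.** Let $K\subseteq K'$ be convex. We say that $K$ is *$\tau$-spanned in $K'$* if every finite nonempty $Y\subseteq K$ has a convex combination $x$ of at most $\tau$ of its points with

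$$\frac{x-y/\tau}{1-1/\tau}\in K'\qquad\text{for all }y\in Y. \tag{3}$$

For $K'=K$ this is (1). By convexity, (3) extends to all $y\in\mathrm{conv}(Y)$. It holds whenever $x$ is a convex combination of points of $K'$ in which $y$ has weight at least $1/\tau$.

**Example 2.2.** (a) A halfspace is $2$-spanned: let $x$ be a point of $Y$ with largest slack. (b) An $n$-dimensional simplex is not $\tau$-spanned for $\tau\le n$. If $Y$ is its vertex set, then (1) forces $x$ to use every vertex.

**Lemma 2.3.**

- (a) If $K$ is $\tau$-spanned in $K'$, the same holds for their images, and for their preimages, under an affine map.
- (b) An intersection of $k$ sets that are $\tau$-spanned is $k\tau$-spanned.
- (c) Let $K$ be $\tau$-spanned with $\tau\ge4$. Let $s_1,\dots,s_m$ be affine functions and $\sigma_1,\dots,\sigma_m>0$. Then $K\cap\{\sigma_i\le s_i\le4\sigma_i\ \forall i\}$ is $\tau$-spanned in $K\cap\{s_i\ge0\ \forall i\}$.

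*Proof.* (a) For images, lift each point of $Y$ to $K$, apply the definition and map back. For preimages, apply the definition to the image of $Y$ and use the same weights on $Y$. In both cases the left-hand side of (3) commutes with the map.

(b) Let $x_i$ satisfy (1) for the $i$th set, and let $x$ be the mean of the $x_i$. For each $y\in Y$ and each $i$, the point $x$ is a convex combination of points of the $i$th set in which $y$ has weight $1/(k\tau)$. So the left-hand side of (3), with $k\tau$ in place of $\tau$, lies in all $k$ sets.

(c) Take $x$ as in (1). Since $x\in\mathrm{conv}(Y)$, we have $s_i(x)-s_i(y)/\tau\ge\sigma_i-4\sigma_i/\tau\ge0$. ∎

The next lemma turns points slightly outside $K$ into a point of $K'$.

**Lemma 2.4.** Let $K$ be $\tau$-spanned in $K'$, let $c\in K$, and put $\eta=1/(2\tau^2)$. Suppose that $Y\subseteq c+(1+\eta)(K-c)$ is finite and that $\mathrm{conv}(Y)$ contains a point $z\in c+\frac12(K-c)$. Then there are $y_1,\dots,y_\tau\in Y$, not necessarily distinct, whose mean lies in $K'$.

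*Proof.* Translate so that $c=0$. By Lemma 2.3(a), $(1+\eta)K$ is $\tau$-spanned in $(1+\eta)K'$. So there is a convex combination $x=\sum_{i=1}^\tau\mu_iy_i$ of points of $Y$ with
$$x\in \tfrac1\tau z+\left(1-\tfrac1\tau\right)(1+\eta)K'.$$
The mean $\bar y$ of the $y_i$ equals $x/\tau+\sum_i(1-\mu_i)y_i/\tau$, and each $y_i$ lies in $(1+\eta)K'$. With $\lambda=\tau^{-2}$ we obtain
$$\bar y\in\lambda z+(1-\lambda)(1+\eta)K'\subseteq\left(\tfrac\lambda2+(1-\lambda)(1+\eta)\right)K'.$$
The last factor is at most $1-\lambda/2+\eta=1$, and $0\in K'$. ∎

## 3 A cutting-plane algorithm

We prove the following more detailed form of Theorem I.

**Theorem 3.1.** Let $K\subseteq K'\subset\mathbb R^n$ be centered convex bodies with common data $a_0,r,R$, and let $K$ be $\tau$-spanned in $K'$. In randomized time $\tau^{O(n)}\cdot\mathrm{poly}$ one can either find an integer point within distance $\epsilon$ of $K'$, or assert that $K\cap\mathbb Z^n=\emptyset$.

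### 3.1 Two known subroutines

**Proposition 3.2.** Given a centered convex body $C\subset\mathbb R^n$, one can compute a rational point $c$ and a rational matrix $A\succ0$ as follows, in randomized polynomial time and with exponentially small failure probability. With $E=\{v:v^TA^{-1}v\le1\}$ and $S=(C-c)\cap(c-C)$:

- (i) $E\subseteq C-c\subseteq6nE$;
- (ii) $\mathrm{vol}(S)\ge3^{-n}\mathrm{vol}(C)$;
- (iii) each side of any hyperplane through $c$ contains at most $3/4$ of the volume of $C$.

*Proof.* Let $c^*$ and $\Sigma$ be the centroid and covariance matrix of $C$. Put $E^*=\{v:v^T\Sigma^{-1}v\le1\}$ and $S^*=(C-c^*)\cap(c^*-C)$. Sampling [20] yields $c\in c^*+\frac1{10}E^*$ and a matrix $\tilde\Sigma$ with $\frac12\Sigma\preceq\tilde\Sigma\preceq2\Sigma$. Take $A=\tilde\Sigma/4$.

Part (i) follows from $E^*\subseteq C-c^*\subseteq(n+1)E^*$ [19]. Next, $S\supseteq\frac9{10}S^*$ and $\mathrm{vol}(S^*)\ge2^{-n}\mathrm{vol}(C)$ [24], which gives (ii). Finally, each halfspace containing $c$ holds at least a fraction $1/e-1/10>1/4$ of the volume [7]. ∎

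**Proposition 3.3** (Dadush and Kun [13]). Fix $\gamma>0$. Let $P\subset\mathbb R^n$ be a convex body centered at the origin in the sense of Definition 1.1, with $\mathrm{vol}(P\cap-P)\ge\gamma^n\mathrm{vol}(P)$. Let $\Lambda$ be a rational translate of a rational lattice, $c\in\mathbb Q^n$ and $0<\eta\le1$. In time $2^{O(n)}\eta^{-n}\cdot\mathrm{poly}$ one can either find a point of $\Lambda\cap(c+(1+\eta)P)$, or certify that $\Lambda\cap(c+P)=\emptyset$.

To obtain this form, run their $(1+\eta/2)$-approximate closest vector algorithm for the gauge of $P$, and evaluate the gauge of its answer.

### 3.2 The algorithm

Assume $\epsilon,r\le1\le R$, and set
$$\delta=\frac{\epsilon}{4R},\qquad\omega=\delta r,\qquad\eta=\frac1{2\tau^2},\qquad T=(48n)^2.$$
For $j=1,2$ let $K_j=a_0+(1+j\delta)(K-a_0)$, and define $K_2'$ from $K'$ in the same way. Then

$$K+\omega\mathcal B\subseteq K_1,\qquad K_1+\omega\mathcal B\subseteq K_2, \tag{4}$$

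and $K_2$ is $\tau$-spanned in $K_2'$. Applying the oracle to the dilation of $K'$ about $a_0$ by $1+3\delta$ gives an *acceptance test*. Every point of $K_2'$ passes it, and any point that passes is within distance $\epsilon$ of $K'$.

We run the following steps for each of the $\tau^n$ classes $\Lambda=u+\tau\mathbb Z^n$, with $u\in\{0,\dots,\tau-1\}^n$.

**0.** Set $C=K_1$.

**1.** Apply Proposition 3.2 to $C$. Abandon $\Lambda$ if $E\not\supseteq\frac{\omega}{48n}\mathcal B$, or if more than $4n\ln(16R/\omega)$ cuts have been added. Otherwise put $s=0$, and define
$$\langle v,w\rangle=v^T(A+\omega^2I)^{-1}w,\qquad\|v\|_*=\langle v,v\rangle^{1/2}.$$

**2.** Repeat the following $T$ times. Choose a rational $\beta$ with $\|s\|_*/8\le\beta\le\|s\|_*/6$, and apply Proposition 3.3 to
$$P=\{v\in C-c:\langle s,v\rangle\le\beta\}.$$

- If a point $y$ is returned, record it and replace $s$ by $s+(y-c)$.
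- If no point is returned and $s=0$, abandon $\Lambda$.
- If no point is returned and $s\ne0$, add the cut $\langle s,x-c\rangle\ge0$ to $C$, discard the recorded points and go to 1.

**3.** Let $z=c+s/T$, the mean of the recorded points. By Carathéodory's theorem, choose a set $Y$ of at most $n+1$ recorded points with $z\in\mathrm{conv}(Y)$. Test the mean of every multiset of $\tau$ points from $Y$, and return one that passes.

If all classes are abandoned, we assert that $K\cap\mathbb Z^n=\emptyset$.

The analysis has three steps. Throughout, we assume that all calls to Proposition 3.2 succeed. The unit ball $\hat E$ of $\|\cdot\|_*$ satisfies

$$E\cup\omega\mathcal B\subseteq\hat E\subseteq E+\omega\mathcal B, \tag{5}$$

as one sees by comparing support functions.

**Proposition 3.4.** The sets $P$ in step 2 satisfy the hypotheses of Proposition 3.3 with $\gamma=1/144$.

*Proof.* By (5), $P$ contains $E/8$, and hence a known ball about the origin. Also,
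$$P\cap-P=\{v\in S:|\langle s,v\rangle|\le\beta\}.$$
If $s=0$ this set is $S$. Otherwise $|\langle s,v\rangle|\le6n\|s\|_*\le48n\beta$ on $S$. By Brunn's theorem, the volumes of parallel sections of the symmetric body $S$ do not increase as they move away from the origin. Therefore, in both cases,
$$\mathrm{vol}(P\cap-P)\ge\frac{\mathrm{vol}(S)}{48n}\ge144^{-n}\mathrm{vol}(C)\ge144^{-n}\mathrm{vol}(P).\qquad∎$$

**Proposition 3.5.** If $x^*\in K\cap\Lambda$, then $x^*+\frac\omega8\mathcal B\subseteq C$ at all times, and $\Lambda$ is never abandoned.

*Proof.* The inclusion holds initially by (4). Suppose step 2 returns no point. Then $x^*\notin c+P$, although $x^*\in C$. Hence $s\ne0$ and $\langle s,x^*-c\rangle>\|s\|_*/8$. By (5), each $v\in\frac\omega8\mathcal B$ has $\|v\|_*\le1/8$. So $x^*+v$ satisfies the new cut, and the inclusion is preserved.

It follows that $6nE$ contains a ball of radius $\omega/8$. By symmetry it contains $\frac\omega8\mathcal B$. Finally, each cut multiplies the volume of $C$ by at most $3/4$, and $K_1$ lies in a ball of radius $2R$. So the number of cuts is at most $n\ln(16R/\omega)/\ln(4/3)$, which is below the limit in step 1. ∎

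**Proposition 3.6.** If step 3 is reached, it returns an integer point.

*Proof.* Let $s_t$ be the value of $s$ after $t$ points have been recorded, and put $a=12n$. The next point $y$ lies in $c+(1+\eta)P$, where $\eta\le1/2$. So $\|y-c\|_*\le a$ and $\langle s_t,y-c\rangle\le\|s_t\|_*/4$. This gives
$$\|s_{t+1}\|_*^2\le\|s_t\|_*^2+\tfrac12\|s_t\|_*+a^2.$$
Induction, using $(t+1)^{3/2}\ge t^{3/2}+\sqrt t$, shows that $\|s_t\|_*\le t/4+a\sqrt t$. At $t=T$ we obtain $\|z-c\|_*\le1/2$.

By (4) and (5), $c+\hat E\subseteq K_1+\omega\mathcal B\subseteq K_2$. Thus $z\in c+\frac12(K_2-c)$. Since $C\subseteq K_2$, we also have $Y\subseteq c+(1+\eta)(K_2-c)$.

By Lemma 2.4, one of the tested means lies in $K_2'$, so it passes the test. Every tested mean is integral, because it is the mean of $\tau$ points of $u+\tau\mathbb Z^n$. ∎

*Proof of Theorem 3.1.* Correctness follows from Propositions 3.4–3.6.

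After a cut, $C$ still contains half of $c+E$, and hence an explicit ball of radius $\omega/(200n)$. So $C$ remains a centered convex body, with bounds on its radii that do not deteriorate. Consequently $c$ and $A$ can be rounded to a fixed polynomial number of bits, and the cuts have polynomial size.

Each class needs polynomially many subroutine calls, each taking time $2^{O(n)}\tau^{2n}\cdot\mathrm{poly}$. Step 3 tests at most $(\tau+1)^n$ points. There are $\tau^n$ classes, so the total time is $\tau^{O(n)}\cdot\mathrm{poly}$. We stop the algorithm if it exceeds this bound, and we make the failure probability in Proposition 3.2 small enough for a union bound over all calls. ∎

## 4 Cases with dimension-free bounds

All three parts of Theorem II follow from one criterion. It asks for a function that can be doubled by moving toward $y$ whenever the boundary lies just behind the current point.

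**Lemma 4.1.** Let $K$ be closed and convex, let $\tau\ge4$ be an integer, and put $\kappa=2/(\tau-2)$. Let $h:K\to[0,\infty)$ be continuous, and positive on a dense subset of $K$. Suppose that:

- **(A)** If $x,y\in K$ and $x-\kappa(y-x)\notin K$, then $h(x')\ge2h(x)$ for some $x'\in[x,y]$.
- **(B)** If $y,b\in K$, then $h(y+s(b-y))\ge2^{1-\tau}h(b)$ for some $s\in[0,1/\tau]$.

Then $K$ is $\tau$-spanned.

*Proof.* Let $Y\subseteq K$ be finite and nonempty. Assume first that the maximum $M$ of $h$ over $\mathrm{conv}(Y)$ is positive, and let $b$ attain it. Pick $y_0\in Y$. By (B), we can start at a point $x=y_0+s(b-y_0)$ with $s\le1/\tau$ and $h(x)\ge2^{1-\tau}M$.

While some $y\in Y$ has $x-\kappa(y-x)\notin K$, replace $x$ by the point $x'$ from (A). Each step at least doubles $h(x)$ and stays in $\mathrm{conv}(Y)$, so there are at most $\tau-1$ steps. The weight on $b$ never increases. Hence the final point has the form
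$$x=(1-s)\bar x+sb,\qquad0\le s\le1/\tau,$$
where $\bar x$ is a convex combination of at most $\tau$ points of $Y$.

At termination, $x-\kappa(v-x)\in K$ for all $v\in Y$, and hence for all $v\in\mathrm{conv}(Y)$. Equivalently, $x\in\frac2\tau v+(1-\frac2\tau)K$. Given $y\in Y$, take $v=(y+b)/2$. Then for some $w\in K$,
$$(1-s)\bar x=\tfrac1\tau\,y+\left(\tfrac1\tau-s\right)b+\left(1-\tfrac2\tau\right)w.$$
So $\bar x$ is a convex combination of points of $K$ in which $y$ has weight at least $1/\tau$. This is (1).

If $M=0$, approximate the points of $Y$ by points of $K$ at which $h>0$. Along a subsequence, the set of indices used is constant and the weights converge. Since $K$ is closed, (1) passes to the limit. ∎

### 4.1 Spanning when the boundary has bounded degree

We use two classical facts [29] about a univariate polynomial $\varphi$ of degree at most $D$.

- Markov's inequality: on an interval of length $\ell$, $\max|\varphi'|\le(2D^2/\ell)\max|\varphi|$.
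- Chebyshev's growth bound: $|\varphi(u)|\le(2u)^D\max_{[-1,1]}|\varphi|$ for $u\ge1$.

*Proof of Theorem II(a).* Let $\pi$ be the given polynomial. Put $h=|\pi|$ and $\tau=10D^2$, so that $\kappa\le1/(4D^2)$. Since $K$ has nonempty interior, $h$ is positive on a dense subset of $K$.

To check (A), let $\varphi(t)=\pi(x+t(y-x))$ and $\mu=\max_{[-\kappa,1]}|\varphi|$. We may assume $\mu>0$. The line meets the boundary of $K$ at some $t\in[-\kappa,0]$, and $\varphi$ vanishes there. By Markov's inequality,
$$|\varphi(t)|\le2D^2\mu\kappa\le\mu/2\qquad\text{for }-\kappa\le t\le0.$$
So $\mu$ is attained in $[0,1]$, and $\mu\ge2|\varphi(0)|$.

To check (B), apply the growth bound to $s\mapsto\pi(y+s(b-y))$, after mapping $[0,1/\tau]$ onto $[-1,1]$. This gives
$$h(b)\le(4\tau)^D\max_{0\le s\le1/\tau}h(y+s(b-y)).$$
Finally, $(4\tau)^D\le2^{\tau-1}$ because $\log_2(40D^2)\le9D$. ∎

### 4.2 Spanning when there is a self-concordant barrier

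A $\nu$-self-concordant barrier $F$ for $K$ has the following properties [26].

- $F$ tends to $+\infty$ at the boundary of $K$.
- The function $e^{-F/\nu}$ is concave.
- $\nabla F(x)^T(y-x)\le\nu$ for all $x\in\mathrm{int}(K)$ and $y\in K$.
- If $x\in\mathrm{int}(K)$ and $v^T\nabla^2F(x)v<1$, then $x+v\in K$.

*Proof of Theorem II(b).* Let $h=e^{-F}$, extended by zero to the boundary. Let $\tau=42\nu^2$, so that $\kappa\le1/(10\nu+10)$. Concavity of $h^{1/\nu}$ gives
$$h(y+(b-y)/\tau)\ge\tau^{-\nu}h(b)\ge2^{1-\tau}h(b),$$
which proves (B).

For (A) we may assume $x\in\mathrm{int}(K)$. Let $\varphi(t)=F(x+t(y-x))$ for $0\le t<1$. The point with parameter $-\kappa$ is outside $K$, so $\varphi''(t)\ge(t+\kappa)^{-2}$. Also $\varphi'(1/2)\le2\nu$. Hence
$$\varphi'(t)\le2\nu+2-\frac1{t+\kappa}\qquad\text{for }0\le t\le\tfrac12.$$
Integrating up to $t_1=1/(2\nu+2)$ yields
$$\varphi(t_1)-\varphi(0)\le1-\ln(1+t_1/\kappa)\le1-\ln6<-\ln2.\qquad∎$$

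### 4.3 Spanning when $K$ is an $\ell_p$ ball

Let $w(s)=\mathrm{sgn}(s)|s|^{p-1}$, which is continuous and strictly increasing. Define
$$c_p=\sup_{a\in\mathbb R}\ \frac{w(a+\frac14)-w(a-1)}{w(a+\frac34)-w(a+\frac14)}.$$
The ratio is continuous in $a$ and tends to $5/2$ as $|a|\to\infty$. So $c_p$ is finite.

*Proof of Theorem II(c).* Let $h(x)=1-\|x\|_p^p$, and let $\tau$ be an integer with $\tau\ge18+32c_p$. Then $\kappa\le1/(8+16c_p)$. Condition (B) holds with $s=1/\tau$, since $h$ is concave and nonnegative on $K$.

For (A), put $v=y-x$ and $\varphi(t)=\|x+tv\|_p^p$. Let $\Gamma$ be the maximum of $h$ over $[x,y]$. On $[0,1]$ we have $1-\Gamma\le\varphi\le1$. By convexity,
$$-4\Gamma\le\varphi'(\tfrac14)\le\varphi'(\tfrac34)\le4\Gamma.$$
Moreover,
$$\varphi'(t)=p\sum_{i:\,v_i\ne0}|v_i|^p\,w(x_i/v_i+t).$$
Applying the definition of $c_p$ to each term gives
$$\varphi'(\tfrac14)-\varphi'(-1)\le c_p\left(\varphi'(\tfrac34)-\varphi'(\tfrac14)\right)\le8c_p\Gamma.$$
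Thus $\varphi'\ge-(4+8c_p)\Gamma$ on $[-1,0]$. Since $\varphi(-\kappa)>1$, we conclude that
$$h(x)<\varphi(-\kappa)-\varphi(0)\le\kappa(4+8c_p)\Gamma\le\Gamma/2.\qquad∎$$

## 5 Single-exponential optimization

### 5.1 Convex polynomial mixed-integer programs

*Proof of Theorem III.* On the ball of radius $R+2$, all functions in (2) have values and Lipschitz constants bounded by $2^{\mathrm{poly}(L)}$. By bisection it therefore suffices to do the following for a given rational $\theta$. Either assert that no feasible point has $Q\le\theta$, or find a mixed-integer point that satisfies $Q\le\theta$ and all constraints to within $\epsilon/2$.

Let $f_1,\dots,f_{k+2}$ be the functions $g_1,\dots,g_k$, $\|x\|^2-R^2$ and $Q-\theta$. Define
$$G=\{x:f_j(x)\le\epsilon/4\ \ \forall j\},\qquad s_i(x)=b_i-a_i^Tx+\epsilon/4.$$
If $G$ has nonempty interior, its boundary lies in the zero set of the product of the nonconstant polynomials $f_j-\epsilon/4$. By Theorem II(a), $G$ is then $\tau$-spanned with $\tau=10(k+2)^2D^2$.

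Suppose $x^*$ is feasible and $Q(x^*)\le\theta$. Then $\epsilon/4\le s_i(x^*)\le2^{\mathrm{poly}(L)}$. So for each $i$, one of $\mathrm{poly}(L)$ powers of two, $\sigma_i$, satisfies $\frac32\sigma_i\le s_i(x^*)\le3\sigma_i$. We try all $L^{O(m)}$ vectors $\sigma$, and put
$$G_\sigma=G\cap\{\sigma_i\le s_i\le4\sigma_i\ \forall i\},\qquad G'=G\cap\{s_i\ge0\ \forall i\}.$$

For the correct $\sigma$, the set $G_\sigma$ contains a ball about $x^*$ of known radius $r_0=2^{-\mathrm{poly}(L)}$. The ellipsoid method [15] either shows that $G_\sigma$ contains no ball of radius $r_0$, in which case we discard $\sigma$, or finds inside it a ball of radius $2^{-\mathrm{poly}(L)}$.

In the second case, let $K$ and $K'$ be the projections of $G_\sigma$ and $G'$ onto the integer coordinates. They are centered convex bodies, and the ellipsoid method implements their oracles in polynomial time. By Lemma 2.3(a) and (c), $K$ is $\tau$-spanned in $K'$.

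Apply Theorem 3.1 with a small tolerance $\epsilon'=2^{-\mathrm{poly}(L)}$. If $x^*$ exists, then for the correct $\sigma$ we obtain $z\in\mathbb Z^n$ within distance $\epsilon'$ of $K'$. Whenever such a $z$ is found, convex minimization yields $y\in\mathbb Q^d$ with $(z,y)$ within distance $2\epsilon'$ of $G'$. By the Lipschitz bounds, $(z,y)$ has the required accuracy. If no $\sigma$ produces a point, we assert that $x^*$ does not exist.

When $d=0$, all functions in (2) take integer values at the returned point and at an optimal point. So errors smaller than $1$ are zero. ∎

### 5.2 Closest vectors in $\ell_p$ norms

*Proof of Theorem IV.* (i) Write $f(x)=\|Wx-t\|_p$. For $0\le\theta\le\|t\|_1$, let $K=\{x:f(x)\le\theta+\epsilon/4\}$. This set is an affine preimage of an $\ell_p$ ball. By Theorem II(c) and Lemma 2.3(a), it is $\tau_p$-spanned.

Convex minimization either shows that $f>\theta$ everywhere, or finds $a_0$ with $f(a_0)\le\theta+\epsilon/8$. In the second case $K$ is a centered convex body with radii between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$, because $W$ is integral and has rank $n$.

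Theorem I, with a sufficiently small tolerance, then finds an integer point with $f\le\theta+\epsilon/2$, or asserts that none has $f\le\theta$. Bisection on $\theta$ proves (i).

(ii) Only integer points with $f\le\|t\|_1+1$ matter. If $p$ is an integer, distinct values of $f^p$ at such points differ by at least $1$. So (i) with $\epsilon=2^{-\mathrm{poly}}$ returns an exact minimizer.

Now let $p=a/b$ with $a,b$ positive integers. The difference of two such values of $f^p$ is a signed sum of $2N$ $b$th roots of integers. It is therefore an algebraic integer of degree at most $b^{2N}$. All its conjugates have modulus at most $H=2N(\|t\|_1+1)^p$.

If the difference is nonzero, the product of its conjugates is a nonzero integer. Its absolute value is then at least $H^{-b^{2N}}$. So it suffices to apply (i) with $\log(1/\epsilon)=b^{2N}\cdot\mathrm{poly}$. When $N=O(n)$, the running time is $2^{O(n)}\cdot\mathrm{poly}$. ∎
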